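\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mo}{\mathcal{M}}
\newcommand{\Om}{\Omega}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nn}{\vec n}

\title{\sc Regularity for parabolic systems with an anti-symmetric potential and the harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the parabolic counterpart of the regularity theorem of Rivi\`ere and Struwe, in the interior and under mixed Neumann and Dirichlet conditions. No differentiability in time is required of the potential or of the solution. It follows that, in every dimension and for every closed target, a weak solution of the harmonic map flow is smooth and unique once its spatial gradient is small in the critical parabolic Morrey space. On surfaces this removes the hypothesis $\p_tu\in L^2$ from Freire's uniqueness theorem.
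\end{abstract}

\section{Introduction}

The harmonic map flow deforms a map between Riemannian manifolds in the direction of steepest descent of its energy. Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $m\geq2$, possibly with boundary, and let $N\subset\R^n$ be a smooth closed submanifold. The negative gradient flow of $E(u)=\frac12\int_M|du|^2$ is
\begin{equation}\label{flow}
\p_tu-\Delta_gu=\mathcal A(u)(du,du),
\end{equation}
where $\mathcal A$ is, up to sign, the second fundamental form of $N$. By a \emph{weak solution} we mean a map $u\in L^2((0,T),W^{1,2}(M,N))$ satisfying \eqref{flow} in the sense of distributions. The right hand side is then only integrable. For $m\geq3$ weak solutions can be everywhere discontinuous \cite{Ri95}, and they need not be determined by their data \cite{Co}.

Write $z=(x,t)$ and $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. The scale invariant smallness condition attached to \eqref{flow} is
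\begin{equation}\label{small}
r^{-m}\int_{Q_r(z)}|du|^2\leq\eps^2\qquad\text{for all small cylinders }Q_r(z).
\end{equation}
For maps independent of time, \eqref{small} implies smoothness. This is the core of the partial regularity theorems of Evans \cite{Ev} and Bethuel \cite{Be}. Rivi\`ere \cite{Ri07} and Rivi\`ere--Struwe \cite{RS} showed that the underlying statement is linear: it holds for all systems $-\Delta u=\Om\cdot\D u$ with $\Om$ anti-symmetric.

The known results for the flow ask for more than \eqref{small}. Partial regularity under stationarity conditions, or under monotonicity and local energy inequalities, is due to Feldman \cite{Fe} and Chen--Li--Lin \cite{CLL} for spheres, to Chen--Wang \cite{CW} for homogeneous targets, and to Liu \cite{Liu} and Moser \cite{Mo} (the latter for $m\leq4$) for general targets. See \cite{DHSW} for a recent fractional analogue with spherical target. Without such conditions, the closest result known to us is the following one of Huang and Wang, which we quote for the exponent two.

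\begin{thm}[\cite{HW}]\label{thm:old}
Let $N$ be a round sphere or a compact homogeneous space. There exists $\eps>0$ such that weak solutions with $\p_tu\in L^2$ and
$$r^{-m}\int_{Q_r(z)}\big(|du|^2+r^2|\p_tu|^2\big)\leq\eps^2\qquad\text{for all small cylinders}$$
are smooth in the interior, and are determined by their initial and Dirichlet data.
\end{thm}

The case of a general target was left open there. The elliptic theory does not apply directly, because \eqref{small} gives no Morrey bound on individual time slices, and a Coulomb frame chosen on each slice comes with no control in time.

Here we settle the general case, and we also remove every hypothesis on $\p_tu$. This follows from a parabolic version of the Rivi\`ere--Struwe theorem. To state it, let $\Mo^{p,\lambda}$ denote the parabolic Morrey spaces (see appendix \ref{app:morrey}), so that \eqref{small} is a bound in $\Mo^{2,m}$. Let $a=(a^{ij}(x))$ be symmetric, with
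\begin{equation}\label{ell}
\Lambda^{-1}Id\leq a\leq\Lambda\,Id,\qquad|\D a|\leq\Lambda .
\end{equation}
We write $\Om\cdot\D u=\Om^i\p_iu$ and sum over repeated indices. H\"older norms refer to the parabolic distance.

\begin{thm}\label{thm:int}
Let $m,n\geq1$, $0<\alpha<1$ and $1\leq p<\frac{2-\alpha}{1-\alpha}$. There exist $\eps=\eps(m,n,\Lambda,\alpha)>0$ and $C=C(m,n,\Lambda,\alpha,p)$ with the following property. Let $\Om\in\Mo^{2,m}(Q_1,so(n)\otimes\R^m)$ and $f\in\Mo^{1,m+\alpha}(Q_1,\R^n)$. Let $u\in L^2(Q_1,\R^n)$, with $\D u\in\Mo^{2,m}(Q_1)$, weakly solve
\begin{equation}\label{main}
\p_tu-\dv(a\D u)=\Om\cdot\D u+f .
\end{equation}
If $\|\Om\|_{\Mo^{2,m}(Q_1)}\leq\eps$, then
$$[u]_{C^{0,\alpha}(Q_{1/2})}+\|\D u\|_{L^p(Q_{1/2})}\leq C\big(\|\D u\|_{\Mo^{2,m}(Q_1)}+\|f\|_{\Mo^{1,m+\alpha}(Q_1)}\big).$$
\end{thm}

At the boundary we allow the mixed conditions studied in the elliptic case by Sharp and Zhu \cite{SZ}. Put $Q_r^+=Q_r\cap\{x_m>0\}$ and $I=Q_1\cap\{x_m=0\}$, and let $\p_{\nn}$ be the conormal derivative.

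\begin{thm}\label{thm:bdry}
Let $0\leq s\leq n$ and assume that $a^{im}=0$ on $I$ for $i<m$. Let $\hat u$ be a map with $\D\hat u,\D^2\hat u,\p_t\hat u\in L^\infty(Q_1^+)$. Then Theorem \ref{thm:int} holds with $Q_r^+$ in place of $Q_r$ for weak solutions of \eqref{main} subject to
\begin{equation}\label{bcflat}
\p_{\nn}u^i=\p_{\nn}\hat u^i\quad(1\leq i\leq s),\qquad u^j=\hat u^j\quad(s<j\leq n)\qquad\text{on }I,
\end{equation}
provided that $C(\|\D\hat u\|_{L^\infty}+\|\D^2\hat u\|_{L^\infty}+\|\p_t\hat u\|_{L^\infty})$ is added to the right hand side of the estimate.
\end{thm}

\begin{rmk}
Our starting point is the scheme of Sharp and Zhu \cite{SZ}. They observe that the anti-symmetric structure survives a simultaneous even and odd reflection of the components, so that a mixed boundary problem becomes an interior one. They then pass from a H\"older estimate to super-critical integrability of the gradient, as in \cite{ST,Sh}. We keep this scheme.

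The new part is the H\"older estimate, for which \cite{SZ} relies on the Coulomb frame of \cite{RS}. We use instead an ordered product of rotations, one for each dyadic scale, whose generators solve the \emph{backward} heat equation. Frames built one scale at a time go back to Tao's work on wave maps \cite{Tao}, see also \cite{Tat}. Like the argument of Chang--Wang--Yang \cite{CWY} for spheres, the proof avoids Hardy spaces.
\end{rmk}

\begin{rmk}
Anti-symmetry is essential, as the stationary solution $\log\log(1/|x|)$ of $-\Delta u=|\D u|^2$ in dimension two shows. No regularity of $\Om$ is needed. For example, Theorem \ref{thm:int} applies to the flow $\p_tu-\Delta u=-2H\,\p_1u\wedge\p_2u$ of surfaces in $\R^3$ with $H$ merely bounded and measurable.
\end{rmk}

We return to \eqref{flow}. If $\p M\neq\emptyset$ we fix $0\leq s\leq n$ and a smooth map $\mathfrak k:\p M\to\R^{n-s}$, and require all weak solutions to satisfy
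\begin{equation}\label{bc}
\p_{\nn}u^i=0\quad(1\leq i\leq s),\qquad u^j=\mathfrak k^j\quad(s<j\leq n)\qquad\text{on }\p M .
\end{equation}
This covers the Dirichlet problem, the Neumann problem, and the free boundary problem on the fixed point set of an isometric involution of $N$ (see section \ref{sec:flow}). In the next three theorems the constants depend only on $M$, $N$ and $\mathfrak k$.

\begin{thm}\label{thm:reg}
There exist $\eps_0,r_0,C>0$ such that the following holds. Let $u$ be a weak solution of \eqref{flow}, let $r\leq r_0$ and let $Q_r(z_0)\subset M\times(0,T)$. If $\|du\|_{\Mo^{2,m}(Q_r(z_0))}\leq\eps\leq\eps_0$, then $u$ is smooth in $Q_{r/2}(z_0)$, up to $\p M$, and
$$r\|du\|_{L^\infty(Q_{r/2}(z_0))}\leq C(\eps+r).$$
\end{thm}

\begin{thm}\label{thm:uniq}
There exists $\eps_1>0$ such that the following holds. Let $u,v$ be weak solutions of \eqref{flow} on $M\times(0,T)$. Suppose that for some $r_1>0$
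\begin{equation}\label{hyp}
r^{-m}\int_{Q_r(z)\cap(M\times(0,T))}|du|^2\leq\eps_1^2\qquad\text{for all $z$ and all $r\leq r_1$,}
\end{equation}
and that the same holds for $v$. If $u(t)-v(t)\to0$ in $L^2(M)$ as $t\downarrow0$, then $u=v$.
\end{thm}

\begin{rmk}
By H\"older's inequality, \eqref{hyp} holds if $du\in L^q_tL^l_x$ with $\frac2q+\frac ml=1$ and $2\leq q<\infty$. It also holds if $du\in C([0,T],L^m)$. Thus Theorem \ref{thm:uniq} gives uniqueness in the Serrin classes of \cite{HW} and in the class $C_tW^{1,m}$ of Lin--Wang \cite{LW}, without assuming that $\p_tu\in L^2$.
\end{rmk}

On a closed surface, Struwe \cite{St} constructed a global weak solution with non-increasing energy for any data in $W^{1,2}(M,N)$. Freire \cite{Fr} proved that it is the only such solution with $\p_tu\in L^2$. Uniqueness fails if the energy may jump up by the energy of a bubble \cite{BDH,To}. Let $\eps^*\in(0,\infty]$ be the infimum of the energies of non-constant harmonic maps $S^2\to N$. Topping \cite{To} conjectured that uniqueness holds as long as the upward jumps are smaller than $\eps^*$. For solutions with $\p_tu\in L^2$, Rupflin \cite{Ru} proved uniqueness when the jumps are sufficiently small. She reached the threshold $\eps^*$ under the further assumption that the energy has locally finite variation.

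\begin{thm}\label{thm:2d}
Let $m=2$. Consider weak solutions $u\in C([0,T),L^2)$ of \eqref{flow} such that, for every $t_0\in[0,T)$, the energy $E(u(t_0))$ is finite and
\begin{equation}\label{jump}
\limsup_{t\downarrow t_0}E(u(t))<E(u(t_0))+\eta .
\end{equation}
\begin{itemize}
\item[(a)] If $\eta=\eps_1^2/14$, there is at most one such solution with given initial data. If $M$ is closed, it is Struwe's solution.
\item[(b)] If $M$ is closed, $\p_tu\in L^2(M\times(0,T))$ and $\eta=\eps^*$, then $u$ is Struwe's solution.
\end{itemize}
\end{thm}

\begin{rmk}
Part (a) makes no assumption on $\p_tu$. Part (b) is Topping's conjecture without the finite variation hypothesis. It is a short supplement, whose main step is a standard blow-up argument on time slices. We do not prove (b) without the assumption $\p_tu\in L^2$. Nor do we treat free boundaries on arbitrary submanifolds of $N$, as \cite{SZ} does in the elliptic case, since this would require a variable matrix in front of $\p_tu$ in \eqref{main}.
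\end{rmk}

\paragraph{Layout of the paper}
Section \ref{sec:pde} contains two estimates for constant coefficient systems. We first derive Theorems \ref{thm:int} and \ref{thm:bdry} from them, and then prove them. In section \ref{sec:flow} we put the flow and its boundary conditions in the form \eqref{main}, \eqref{bcflat}. Theorems \ref{thm:reg}, \ref{thm:uniq} and \ref{thm:2d} are proved in section \ref{sec:proofs}. The appendices collect the function spaces and classical estimates that we use.

\section{Supporting PDE results}\label{sec:pde}

Put $|z|=\max\{|x|,|t|^{1/2}\}$, so that $Q_r(z)$ is a ball of radius $r$ and has measure $c\,r^{m+2}$. The symbol $D^l$ stands for any derivative $\p_x^\mu\p_t^\nu$ with $|\mu|+2\nu=l$. Let $a_0$ be a constant matrix satisfying \eqref{ell}, and set
$$L=\p_t-a_0^{ij}\p_i\p_j,\qquad L'=-\p_t-a_0^{ij}\p_i\p_j .$$
We consider solutions, with $u,\D u\in L^2$, of
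\begin{equation}\label{const}
Lu=\Om\cdot\D u+f+\dv H ,
\end{equation}
where each $\Om^i$ is anti-symmetric. We measure $u$ by its mean oscillation and by a seminorm of order one half:
\begin{align*}
o_r(z)&:=\fint_{Q_r(z)}|u-u_{Q_r(z)}|,\\
[u]_Q&:=\sup\Big\{\Big(\frac r{|h|}\Big)^{1/2}\fint_{Q_r(z)}|u(\cdot+h)-u|\ :\ Q_{2r}(z)\subset Q,\ 0<|h|\leq r\Big\}.
\end{align*}
Here $u_{Q_r(z)}$ is the mean value. Parabolic rescaling preserves \eqref{const}, this seminorm, the $\Mo^{2,m}$ norms of $\D u$, $\Om$ and $H$, and the $\Mo^{1,m}$ norm of $f$. Unless stated otherwise, constants in this section depend only on $m$, $n$ and $\Lambda$.

The key estimate is the following.

\begin{prop}\label{prop:key}
Let $u$ solve \eqref{const} in $Q_{10}$, with $\|\Om\|_{\Mo^{2,m}(Q_{10})}\leq1$. Let $\varphi\in C_c^\infty(Q_1,\R^n)$ satisfy $|D^l\varphi|\leq1$ for $l\leq2$. Then
$$\Big|\int u\cdot L'\varphi\Big|\leq C\big([u]_{Q_{10}}\|\Om\|_{L^2(Q_{10})}+\|f\|_{L^1(Q_{10})}+\|H\|_{L^2(Q_{10})}\big).$$
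\end{prop}

Testing the equation with $\varphi$ gives this with $\|\D u\|_{L^2}$ in place of $[u]_{Q_{10}}$. The gain is that the weaker quantity $[u]$ can in turn be recovered from the left hand side.

\begin{prop}\label{prop:decay}
Let $u$ solve \eqref{const} in $Q_1$, with $\|\Om\|_{\Mo^{2,m}(Q_1)}\leq\eps\leq1$. Then for $0<\delta\leq\frac18$
$$[u]_{Q_\delta}\leq C\big(\eps[u]_{Q_1}+\delta\,o_{1/5}(0)+\|f\|_{\Mo^{1,m}(Q_1)}+\|H\|_{\Mo^{2,m}(Q_1)}\big).$$
If $\Om=0$, the first term on the right can be omitted, whether or not $[u]_{Q_1}$ is finite.
\end{prop}

\subsection{Proof of Theorems \ref{thm:int} and \ref{thm:bdry}}

{\bf Proof of Theorem \ref{thm:int}:}
Let $K=\|\D u\|_{\Mo^{2,m}(Q_1)}+\|f\|_{\Mo^{1,m+\alpha}(Q_1)}$ and assume that $\eps\leq1$. In this proof $C$ may also depend on $\alpha$ and $p$.

\emph{Step 1: H\"older continuity.} Fix $z_0=(x_0,t_0)\in Q_{7/8}$. Then $u$ solves \eqref{const} with $a_0=a(x_0)$ and $H=(a-a_0)\D u$. For $r\leq\frac18$ we have
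$$\|f\|_{\Mo^{1,m}(Q_r(z_0))}+\|H\|_{\Mo^{2,m}(Q_r(z_0))}\leq CKr^\alpha .$$
First regard $\Om\cdot\D u$ as part of $f$. Its $\Mo^{1,m}$ norm is at most $K$, by the Cauchy--Schwarz inequality. The case $\Om=0$ of Proposition \ref{prop:decay} and the Poincar\'e inequality \eqref{poincare} give $[u]_{Q_{1/64}(z_0)}\leq CK$.

Now use Proposition \ref{prop:decay} in full, together with Lemma \ref{lem:osc}. For $r\leq\frac1{64}$ we obtain
$$[u]_{Q_{\delta r}(z_0)}\leq C_0(\eps+\delta)[u]_{Q_r(z_0)}+CKr^\alpha,\qquad C_0=C_0(m,n,\Lambda).$$
Choose $\delta\leq\frac18$ with $2C_0\delta\leq\frac12\delta^\alpha$, and let $\eps=\delta$. Iteration gives $[u]_{Q_r(z_0)}\leq CKr^\alpha$. Hence $o_r(z_0)\leq CKr^\alpha$ for $r\leq\frac1{320}$, and Campanato's criterion yields $[u]_{C^{0,\alpha}(Q_{7/8})}\leq CK$.

\emph{Step 2: decay of the gradient.} Let $z_0\in Q_{3/4}$ and $r\leq\frac18$. Let $\zeta\in C_c^\infty(Q_r(z_0))$ be a standard cut-off function, equal to one on $Q_{r/2}(z_0)$. Since $u$ is bounded, we may test \eqref{main} with $\zeta^2(u-u(z_0))$, after mollifying in time. By Step 1,
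$$\int_{Q_{r/2}(z_0)}|\D u|^2\leq CK^2r^{m+2\alpha}+CKr^{\alpha+\frac m2}\|\D u\|_{L^2(Q_r(z_0))}.$$
So $e(r)=r^{-m-2\alpha}\int_{Q_r(z_0)}|\D u|^2$ satisfies $e(r/2)\leq CK^2+\frac12e(r)$, and therefore $e(r)\leq CK^2$. It follows that $\|\Om\cdot\D u\|_{\Mo^{1,m+\alpha}(Q_{3/4})}\leq CK$.

\emph{Step 3: higher integrability.} Take $\zeta\in C_c^\infty(Q_{3/4})$ equal to one on $Q_{1/2}$, and put $w=\zeta(u-u(0))$. Since $a$ is Lipschitz, $F=\p_tw-\dv(a\D w)$ satisfies $\|F\|_{\Mo^{1,m+\alpha}}\leq CK$. We now argue as in the Riesz potential estimate of Adams \cite{Ad}. Let $F^*$ be the parabolic maximal function of $F$. By \eqref{kernel}, for every $\varrho>0$,
$$|\D w(z)|\leq C\int\frac{|F(z')|}{|z-z'|^{m+1}}\,dz'\leq C\big(\varrho F^*(z)+K\varrho^{\alpha-1}\big).$$
Optimising in $\varrho$ gives $|\D w|\leq CK^{\frac1{2-\alpha}}(F^*)^{\frac{1-\alpha}{2-\alpha}}$. The weak type $(1,1)$ bound for $F^*$ now gives $\|\D u\|_{L^p(Q_{1/2})}\leq CK$. \hfill$\square$

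\medskip
{\bf Proof of Theorem \ref{thm:bdry}:}
We follow the reflection argument of \cite{SZ}. The map $w=u-\hat u$ solves \eqref{main} with homogeneous boundary conditions, and with $f$ replaced by
$$\tilde f=f+\Om\cdot\D\hat u-\p_t\hat u+\dv(a\D\hat u).$$
The added terms lie in $\Mo^{1,m+1}$, with the required bound. The boundary conditions mean that $w^j$ has zero trace on $I$ for $j>s$, and that
\begin{equation}\label{weakbc}
\int_{Q_1^+}\big(-w\cdot\p_t\varphi+a^{ij}\p_iw\cdot\p_j\varphi-(\Om\cdot\D w+\tilde f)\cdot\varphi\big)=0
\end{equation}
for all $\varphi\in C_c^\infty(Q_1,\R^n)$ with $\varphi^j|_I=0$ for $j>s$.

Let $\rho$ be the reflection $x_m\mapsto-x_m$, and let $R=\operatorname{diag}(Id_s,-Id_{n-s})$. Put $\sigma_i=1$ for $i<m$ and $\sigma_m=-1$. For $x_m<0$ define, without summation,
$$w=R\,w\circ\rho,\qquad\tilde f=R\,\tilde f\circ\rho,\qquad\Om^i=\sigma_iR(\Om^i\circ\rho)R,\qquad a^{ij}=\sigma_i\sigma_j\,a^{ij}\circ\rho .$$
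The extended $\Om^i$ are anti-symmetric. The extended $a$ satisfies \eqref{ell}, because $a^{im}|_I=0$ for $i<m$. The traces of $w$ from the two sides agree, so $\D w\in L^2(Q_1)$. All Morrey norms at most double.

For arbitrary $\varphi\in C_c^\infty(Q_1,\R^n)$, the integral in \eqref{weakbc} taken over all of $Q_1$ equals the integral over $Q_1^+$ with test function $\varphi+R\,\varphi\circ\rho$. This test function is admissible, so the integral vanishes. Thus $w$ solves \eqref{main} in $Q_1$, and Theorem \ref{thm:int} applies. \hfill$\square$

\subsection{Proof of Propositions \ref{prop:decay} and \ref{prop:key}}

Both proofs use the same compactly supported kernels. Let $r_k=2^{-k}$. For a function $\psi$ put
$$\psi_{(k)}(x,t)=2^{k(m+2)}\psi(2^kx,4^kt),\qquad\check\psi(z)=\psi(-z).$$
Let $\Gamma$ be the fundamental solution of $L$. It is smooth away from the origin and parabolically homogeneous of degree $-m$. Fix $\zeta\in C_c^\infty(Q_{1/64})$ equal to one near the origin. Define $\phi$ and $\theta$ by
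$$L(\zeta\Gamma)=\delta_0-\phi,\qquad\theta(x,t)=\big(\zeta(x/2,t/4)-\zeta(x,t)\big)\Gamma(x,t).$$
Then $\phi$, $\phi_{(-1)}$ and $\theta$ belong to $C_c^\infty(Q_{1/32})$, with bounds that are uniform in $a_0$. Moreover $\int\phi=1$, and $L\theta=\phi-\phi_{(-1)}$ by homogeneity. Hence
\begin{equation}\label{LP}
\phi_{(k)}-\phi_{(k-1)}=4^{-k}L\theta_{(k)},\qquad\check\phi_{(k)}-\check\phi_{(k-1)}=4^{-k}L'\check\theta_{(k)} .
\end{equation}

\medskip
{\bf Proof of Proposition \ref{prop:decay}:}
We assume Proposition \ref{prop:key} for the moment. When $\Om=0$ it follows at once from the equation, without the term containing $[u]$. Put
$$K=\eps[u]_{Q_1}+\|f\|_{\Mo^{1,m}(Q_1)}+\|H\|_{\Mo^{2,m}(Q_1)}.$$
For $z\in Q_{1/2}$ and $k\geq5$ write $Q'=Q_{10r_k}(z)\subset Q_1$ and
$$e_k(z)=[u]_{Q_1}r_k^{-m/2}\|\Om\|_{L^2(Q')}+r_k^{-m}\|f\|_{L^1(Q')}+r_k^{-m/2}\|H\|_{L^2(Q')}.$$
Clearly $e_k\leq CK$. If $Q_r(z)\subset Q_{1/2}$ and $r\geq r_k$, Fubini's theorem gives
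$$\fint_{Q_r(z)}r_k^{-m}\|\Om\|^2_{L^2(Q_{10r_k}(z'))}\,dz'\leq C\Big(\frac{r_k}r\Big)^2\eps^2,$$
and there are corresponding bounds for $|H|^2$ and $|f|$. Thus, for every $Q_r(z)\subset Q_{1/2}$,
\begin{equation}\label{ek}
\fint_{Q_r(z)}e_k\leq CK\min\{1,r_k/r\}.
\end{equation}

In $L^1(Q_{1/2})$ we have $u=\phi_{(4)}*u+\sum_{k\geq5}u_k$, where by \eqref{LP}
$$u_k(z)=(\phi_{(k)}-\phi_{(k-1)})*u(z)=\int u\,L'\big[4^{-k}\theta_{(k)}(z-\cdot)\big].$$
Apply Proposition \ref{prop:key}, rescaled to $Q_{r_k}(z)$, to this test function and to its differences. We get
$$|u_k(z)|\leq Ce_k(z),\qquad|u_k(z+h)-u_k(z)|\leq C\frac{|h|}{r_k}e_k(z)\quad\text{if }|h|\leq\frac{r_k}2 .$$
Let $Q_{2r}(z)\subset Q_\delta$ and $|h|\leq r$. Then \eqref{ek} gives
$$\sum_{k\geq5}\fint_{Q_r(z)}|u_k(\cdot+h)-u_k|\leq CK\sum_k\min\Big\{1,\frac{|h|}{r_k}\Big\}\min\Big\{1,\frac{r_k}r\Big\}\leq CK\frac{|h|}r\Big(1+\log\frac r{|h|}\Big).$$
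This is at most $CK(|h|/r)^{1/2}$. The corresponding difference of $\phi_{(4)}*u$ is at most $C|h|\,o_{1/5}(0)$, and $|h|\leq\delta(|h|/r)^{1/2}$. The estimate follows. \hfill$\square$

\medskip
{\bf Proof of Proposition \ref{prop:key}:}
Put $\beta=[u]_{Q_{10}}$, which we may assume to be finite. Extend $\Om$ by zero outside $Q_{10}$, and note that $\|\Om\|_{L^2}\leq C$.

\emph{Step 1: decomposition of the potential.} Let $\kappa_k=\check\phi_{(k)}$ and define
$$\Om_k=(3\kappa_k*\kappa_k-2\kappa_k*\kappa_k*\kappa_k)*\Om\qquad(k\geq0).$$
These are smooth and anti-symmetric, and $\Om_k\to\Om$ in $L^2$. We use the identity
$$(3X^2-2X^3)-(3Y^2-2Y^3)=(X-Y)\big(3(X+Y)-2(X^2+XY+Y^2)\big),$$
whose last factor vanishes at $X=Y=1$. It shows that $\Om_k-\Om_{k-1}=(\kappa_k-\kappa_{k-1})*W_k$, where $W_k=\chi_{(k)}*\Om$ and
$$\chi=3(\kappa_0+\kappa_{-1})-2(\kappa_0*\kappa_0+\kappa_0*\kappa_{-1}+\kappa_{-1}*\kappa_{-1})\in C_c^\infty(Q_1),\qquad\int\chi=0 .$$
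Plancherel's theorem and the Morrey bound give, respectively,
\begin{equation}\label{W}
\sum_{k\geq1}\|W_k\|_{L^2}^2\leq C\|\Om\|_{L^2}^2,\qquad|W_k|\leq C2^k .
\end{equation}
By \eqref{LP},
\begin{equation}\label{Xi}
\Om_k^i-\Om_{k-1}^i=L'\Xi_k^i,\qquad\text{where}\quad\Xi_k^i=4^{-k}\check\theta_{(k)}*W_k^i .
\end{equation}

\emph{Step 2: the frame.} Define
$$\xi_k=\p_i\Xi_k^i,\qquad P_0=Id,\qquad P_k=e^{\xi_k}P_{k-1},\qquad\Phi_k=P_k\varphi .$$
Thus $\xi_k$ is smooth, has compact support, and solves $L'\xi_k=\dv(\Om_k-\Om_{k-1})$. It is anti-symmetric, so $P_k\in SO(n)$ and
\begin{equation}\label{bounded}
\Phi_k\in C_c^\infty(Q_1,\R^n),\qquad|\Phi_k|\leq1\qquad\text{for all }k .
\end{equation}
Introduce the majorants
$$b_k(z)=\fint_{Q_{2r_k}(z)}|W_k|,\qquad B_k=1+\sum_{j=1}^kb_j .$$
By \eqref{W} we have $b_k\leq B_k\leq C2^k$. Also $\|b_k\|_{L^2}\leq\|W_k\|_{L^2}$.

In the following pointwise bounds the left hand side is evaluated at any point of $Q_{r_k}(z)$, and the right hand side at $z$. From \eqref{Xi}, for $1\leq j\leq k$ and $l\leq3$, we have $|D^l\Xi_j|\leq Cr_j^{2-l}b_j$. Hence
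\begin{equation}\label{xib}
|D^l\xi_j|\leq Cr_j^{1-l}b_j\quad(l\leq2),\qquad|\Om_k|+r_k|\D\Om_k|\leq CB_k .
\end{equation}
For anti-symmetric $\xi$, Duhamel's formula gives $|\p e^\xi|\leq|\p\xi|$ and $|\D^2e^\xi|\leq C(|\D^2\xi|+|\D\xi|^2)$. All the factors of $P_k$ are orthogonal, and $(\sum_{j\leq k}b_j)^2\leq2\sum_{j\leq k}b_jB_j\leq C\sum_{j\leq k}2^jb_j$. The product rule therefore gives
\begin{equation}\label{Pb}
|\D P_k|\leq C\sum_{j\leq k}b_j,\qquad|\D P_k|^2+|D^2P_k|\leq C\sum_{j\leq k}2^jb_j .
\end{equation}
In particular, $\Phi=\Phi_{k-1}$ satisfies
\begin{equation}\label{Phib}
|D^l(\Phi-\Phi(z))|\leq Cr_k^{1-l}B_k,\qquad|D^l\Phi|\leq Cr_k^{-l}\qquad(l\leq2).
\end{equation}

We also need a bound for $\D P_k$ in $L^2$. Put $\omega_{k-1}=(\D P_{k-1})P_{k-1}^{-1}$. In the Hilbert--Schmidt norm,
$$|\D P_k|^2=|\D P_{k-1}|^2+2\langle e^{-\xi_k}\D e^{\xi_k},\omega_{k-1}\rangle+|\D e^{\xi_k}|^2 .$$
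We have $|e^{-\xi_k}\D e^{\xi_k}-\D\xi_k|\leq Cr_kb_k^2$ and $|\omega_{k-1}|\leq C2^k$. The remaining term is integrated by parts, using \eqref{xib} and \eqref{Pb}:
$$\Big|\int\langle\D\xi_k,\omega_{k-1}\rangle\Big|=\Big|\int\langle\xi_k,\dv\omega_{k-1}\rangle\Big|\leq C\sum_{j<k}2^{j-k}\|b_j\|_{L^2}\|b_k\|_{L^2}.$$
Summing over $k$ and using \eqref{W}, we find that $\|\D P_k\|_{L^2}\leq C\|\Om\|_{L^2}$. Hence
\begin{equation}\label{H1}
\|\D\Phi_k\|_{L^2}\leq C\qquad\text{for all }k .
\end{equation}

\emph{Step 3: a telescoping sum.} Set
$$T_k=\int u\cdot\big(L'\Phi_k-\p_i(\Om_k^i\Phi_k)\big).$$
Testing \eqref{const} with $\Phi_k$ and using the anti-symmetry of $\Om^i$, we get
$$T_k=\int\big(\p_iu\cdot(\Om_k^i-\Om^i)\Phi_k+f\cdot\Phi_k-H^i\cdot\p_i\Phi_k\big).$$
By \eqref{bounded} the first term tends to zero as $k\to\infty$. With \eqref{H1} this gives
\begin{equation}\label{top}
\limsup_{k\to\infty}|T_k|\leq C\big(\|f\|_{L^1}+\|H\|_{L^2}\big).
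\end{equation}
At the other end, $|\Om_0|+|\D\Om_0|\leq C\|\Om\|_{L^2}$. Subtracting the mean of $u$ and using Lemma \ref{lem:osc}, we obtain
\begin{equation}\label{bottom}
\Big|T_0-\int u\cdot L'\varphi\Big|=\Big|\int(u-u_{Q_1})\cdot\p_i(\Om_0^i\varphi)\Big|\leq C\beta\|\Om\|_{L^2}.
\end{equation}
It remains to prove that
\begin{equation}\label{goal}
\sum_{k\geq1}|T_k-T_{k-1}|\leq C\beta\|\Om\|_{L^2}.
\end{equation}

\emph{Step 4: a single increment.} Fix $k\geq1$ and write $\Phi=\Phi_{k-1}$. By \eqref{Xi} we have $T_k-T_{k-1}=T_k'+T_k''$, where
$$T_k'=\int u\cdot\Big(L'(\xi_k\Phi)-\p_i\big((L'\Xi_k^i)\Phi\big)\Big),\qquad T_k''=\int u\cdot\big(L'Y-\p_iZ^i\big),$$
and
$$Y=(e^{\xi_k}-Id-\xi_k)\Phi,\qquad Z^i=\Om_k^i(e^{\xi_k}-Id)\Phi .$$

To estimate $T_k'$, let $\vartheta_z=4^{-k}\check\theta_{(k)}(\cdot-z)$. This is a scalar function supported in $Q_{r_k}(z)$, with $|D^l\vartheta_z|\leq Cr_k^{-m-l}$. Since $\Xi_k^i=\int\vartheta_zW_k^i(z)\,dz$, we can write
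$$T_k'=\int_{Q_2}\Big(\int u\cdot W_k^i(z)\,\mathcal E_{z,i}[\Phi]\Big)dz,\qquad\mathcal E_{z,i}[\Phi]:=L'\big((\p_i\vartheta_z)\Phi\big)-\p_i\big((L'\vartheta_z)\Phi\big).$$
There are two cancellations. First, $\mathcal E_{z,i}$ annihilates constants, so we may replace $\Phi$ by $\Phi-\Phi(z)$. Then \eqref{Phib} gives $|\mathcal E_{z,i}[\Phi]|\leq Cr_k^{-m-2}B_k(z)$. Second, $\mathcal E_{z,i}[\Phi]$ is supported in $Q_{r_k}(z)$ and has integral zero, so we may replace $u$ by $u-u_{Q_{r_k}(z)}$. Therefore
$$|T_k'|\leq C\int_{Q_2}|W_k|\,B_k\,o_{r_k}.$$

For $T_k''$, note that $|\xi_k|\leq C$. By \eqref{xib} and \eqref{Phib}, on $Q_{r_k}(z)$ we have
$$|D^lY|\leq Cr_k^{2-l}b_k(z)^2\quad(l\leq2),\qquad|D^lZ|\leq Cr_k^{1-l}B_k(z)b_k(z)\quad(l\leq1).$$
The functions $\phi_z=\phi_{(k)}(\cdot-z)$ satisfy $\int\phi_z\,dz=1$. Consequently
$$|T_k''|=\Big|\int_{Q_2}\Big(\int(u-u_{Q_{r_k}(z)})\cdot\big(L'(\phi_zY)-\p_i(\phi_zZ^i)\big)\Big)dz\Big|\leq C\int_{Q_2}b_k\,B_k\,o_{r_k}.$$
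Together with the Cauchy--Schwarz inequality, these two bounds give
\begin{equation}\label{incr}
|T_k-T_{k-1}|\leq C\|W_k\|_{L^2}\|B_k\,o_{r_k}\|_{L^2(Q_2)}.
\end{equation}

\emph{Step 5: summation.} Let $1\leq j\leq k$. By Jensen's inequality, Fubini's theorem and Lemma \ref{lem:osc},
$$\int_{Q_2}b_j^2\,o_{r_k}^2\leq\int_{Q_3}|W_j(z)|^2\Big(\fint_{Q_{2r_j}(z)}o_{r_k}^2\Big)dz\leq C\beta^22^{(j-k)/2}\|W_j\|_{L^2}^2 .$$
The same lemma gives $\int_{Q_2}o_{r_k}^2\leq C\beta^22^{-k/2}$. Inserting these bounds into \eqref{incr}, we arrive at
$$\sum_{k\geq1}|T_k-T_{k-1}|\leq C\beta\sum_{k\geq1}\|W_k\|_{L^2}\Big(2^{-k/4}+\sum_{j=1}^k2^{(j-k)/4}\|W_j\|_{L^2}\Big).$$
By Young's inequality for sequences and \eqref{W}, this is at most $C\beta(\|\Om\|_{L^2}+\|\Om\|_{L^2}^2)\leq C\beta\|\Om\|_{L^2}$. This proves \eqref{goal}. The proposition follows from \eqref{top}, \eqref{bottom} and \eqref{goal}. \hfill$\square$

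\section{The harmonic map flow and its boundary value problems}\label{sec:flow}

\subsection{The anti-symmetric structure}

We recall the observation of Rivi\`ere \cite{Ri07}, in a form that needs no normal frame. Let $\Pi=\Pi(u)$ be the orthogonal projection of $\R^n$ onto $T_uN$. Then $\mathcal A(u)(du,du)=-g^{ij}(\p_i\Pi)\p_ju$. We have $\Pi\p_ju=\p_ju$, and $\Pi(\p_i\Pi)\Pi=0$ because $\Pi^2=\Pi$. Hence
$$\mathcal A(u)(du,du)=\Om^j\p_ju,\qquad\Om^j=g^{ij}\big(\Pi\,\p_i\Pi-(\p_i\Pi)\Pi\big)\in so(n),\qquad|\Om|\leq C|\D u| .$$
In local coordinates \eqref{flow} is therefore of the form \eqref{main}, with
$$a^{ij}=g^{ij},\qquad f=g^{ij}\big(\p_i\log\sqrt{\det g}\big)\p_ju .$$
H\"older's inequality gives $\|f\|_{\Mo^{1,m+1}}\leq C\|\D u\|_{\Mo^{2,m}}$.

\subsection{Boundary conditions}

Condition \eqref{bc} is understood as follows. For $j>s$ the trace of $u^j$ is $\mathfrak k^j$, and the weak form of \eqref{flow} holds for all smooth test functions with compact support in time whose last $n-s$ components vanish on $\p M$. In Fermi coordinates along $\p M$ we have $g^{im}=0$ for $i<m$. In these coordinates \eqref{bc} becomes \eqref{bcflat}, where $\hat u^i=0$ for $i\leq s$ and $\hat u^j$ is a smooth extension of $\mathfrak k^j$ for $j>s$.

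The Dirichlet problem is the case $s=0$, and the Neumann problem is the case $s=n$. Now let $\mathcal S$ be the fixed point set of an isometric involution $\sigma$ of $N$, and let $\iota:N\to\R^s$ be an isometric embedding. Then $\frac12(\iota+\iota\circ\sigma,\iota-\iota\circ\sigma)$ embeds $N$ isometrically in $\R^{2s}$, and $\sigma$ becomes the restriction of $R=\operatorname{diag}(Id_s,-Id_s)$. The free boundary conditions $u\in\mathcal S$ and $\p_{\nn}u\perp T_u\mathcal S$ read $Ru=u$ and $R\p_{\nn}u=-\p_{\nn}u$. This is \eqref{bc} with $\mathfrak k=0$.

\section{Regularity and uniqueness for the flow}\label{sec:proofs}

\subsection{All dimensions, the proof of Theorems \ref{thm:reg} and \ref{thm:uniq}}

{\bf Proof of Theorem \ref{thm:reg}:}
The Morrey bound passes to subsets. By a covering argument it suffices to work in a coordinate cylinder of radius comparable to $r$, which either lies in the interior or is centred on $\p M$. Rescale it to $Q_1$ or $Q_1^+$. The first and second derivatives of the rescaled $\hat u$ are then $O(r)$.

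Fix $q>m+2$, and choose $\alpha<1$ with $2q<\frac{2-\alpha}{1-\alpha}$. If $\eps_0$ is small, section \ref{sec:flow} and Theorem \ref{thm:int} or \ref{thm:bdry} give
$$[u]_{C^{0,\alpha}}+\|\D u\|_{L^{2q}}\leq C(\eps+r)$$
on the cylinder of radius $\frac12$. There the right hand side of \eqref{flow} has $L^q$ norm at most $C(\eps+r)$. Each component of $u$ solves a scalar heat equation, with a Dirichlet or a Neumann condition in the boundary case. The linear $L^q$ theory shows that on a smaller cylinder $\D u$ is H\"older continuous and bounded by $C(\eps+r)$. Schauder estimates then give smoothness. \hfill$\square$

\medskip
{\bf Proof of Theorem \ref{thm:uniq}:}
Let $\eps_1\leq\eps_0$. By Theorem \ref{thm:reg} both solutions are smooth on $M\times(0,T)$. Taking $r=\sqrt t$ in that theorem, we find $t_1>0$ such that
\begin{equation}\label{grad}
|du|^2+|dv|^2\leq C(\eps_1^2/t+1)\qquad\text{for }0<t\leq t_1 .
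\end{equation}
The rest of the argument is in the spirit of the uniqueness proofs in \cite{KL,Wa}. If $y,y'\in N$ and $\nu$ is normal to $N$ at $y$, then $|\nu\cdot(y-y')|\leq C|\nu||y-y'|^2$. Since $\mathcal A$ takes normal values, $w=|u-v|^2$ satisfies
$$\p_tw-\Delta_gw\leq Vw,\qquad V=C(|du|^2+|dv|^2).$$
By \eqref{bc} we also have $\p_{\nn}w=0$ on $\p M$. Let $G$ be the Neumann heat kernel of $M$. We apply the maximum principle on $[t_0,t]$ and let $t_0\downarrow0$, using that $w(t_0)\to0$ in $L^1$. This gives
$$w(x,t)\leq\Big(\sup_{M\times(0,t_1]}w\Big)\int_0^t\!\!\int_MG(x,y,t-t')V(y,t')\,dy\,dt'\qquad(0<t\leq t_1).$$
The times $t'\geq t/2$ contribute at most $C(\eps_1^2+t)$ to the integral, by \eqref{grad}. For $t'\leq t/2$ we use the bound \eqref{gauss}, cover $M$ by balls of radius $\sqrt t$, and apply \eqref{hyp}. This part contributes at most $C\eps_1^2$.

Choose $\eps_1$ and then $t_1$ so small that the integral is at most $\frac12$. Since $w$ is bounded, it vanishes on $M\times(0,t_1]$. On compact subintervals of $(0,T)$ the function $V$ is bounded, so the maximum principle gives $w=0$ up to time $T$. \hfill$\square$

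\subsection{Surfaces, the proof of Theorem \ref{thm:2d}}

We show in both cases that for each $t_0$ there is $\tau>0$ such that \eqref{hyp} holds on $M\times(t_0,t_0+\tau)$. Theorem \ref{thm:uniq} then shows that two solutions which agree at time $t_0$ agree on $[t_0,t_0+\tau)$, for some $\tau>0$. The set of times at which they agree is closed, so they agree everywhere. Struwe's solution has non-increasing energy, and so satisfies \eqref{jump} for every $\eta>0$.

By \eqref{jump} and continuity in $L^2$, we have $u(t)\rightharpoonup u(t_0)$ in $W^{1,2}$ as $t\downarrow t_0$.

\medskip
{\bf Proof of (a):}
Weak convergence gives
$$\|d(u(t)-u(t_0))\|_{L^2}^2=2\big(E(u(t))-E(u(t_0))\big)+o(1)\leq3\eta$$
for $t-t_0>0$ small. Choose $r_1$ with $\int_{B_{r_1}(x)}|du(t_0)|^2\leq\eta/2$ for all $x$. Then $\int_{B_{r_1}(x)}|du(t)|^2\leq7\eta$ for these $t$. Integrating in time gives \eqref{hyp}, since $14\eta=\eps_1^2$. \hfill$\square$

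\medskip
{\bf Proof of (b):}
For almost every $t$, the map $u(t)$ solves $-\Delta_gu=\mathcal A(u)(du,du)-\p_tu$ with $\p_tu(t)\in L^2$. We only consider such times, and put $d(t)=1+\|\p_tu(t)\|_{L^2}$. Apply Theorem \ref{thm:ell} with $p=\frac43$ in isothermal coordinates, and use the embedding $W^{1,4/3}\subset L^4$. We obtain $\eps_2,r_2>0$ such that, if $r\leq r_2$ and $\int_{B_r(x)}|du(t)|^2\leq\eps_2$, then
\begin{equation}\label{L4}
\int_{B_{r/2}(x)}|du(t)|^4\leq C\big(r^{-2}\|du(t)\|^4_{L^2(B_r(x))}+r^2\|\p_tu(t)\|^4_{L^2(B_r(x))}\big).
\end{equation}
Let $r(t)$ be the largest $r\leq r_2$ such that $\int_{B_r(x)}|du(t)|^2\leq\eps_2$ for all $x$. We claim that there are $c,\tau>0$ with $r(t)d(t)\geq c$ for $t\in(t_0,t_0+\tau)$.

Otherwise there are $t_k\downarrow t_0$ with $r(t_k)d(t_k)\to0$. In particular $r(t_k)\to0$, so there are points $x_k$ with $\int_{B_{r(t_k)}(x_k)}|du(t_k)|^2=\eps_2$. Rescale $u(t_k)$ about $x_k$ by the factor $r(t_k)$. The tension fields of the rescaled maps have $L^2$ norm at most $r(t_k)d(t_k)\to0$. By Theorem \ref{thm:ell} the maps are locally bounded in $W^{2,4/3}$. So a subsequence converges in $W^{1,2}_{loc}(\R^2)$ to a non-constant harmonic map of finite energy. This map extends to $S^2$ by \cite{SU}, and hence has energy at least $\eps^*$.

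We may assume that $x_k$ converges. Lower semicontinuity of the energy outside small balls around the limit point gives $\liminf_kE(u(t_k))\geq E(u(t_0))+\eps^*$. This contradicts \eqref{jump} and proves the claim.

Now sum \eqref{L4} over a cover of $M$, of bounded overlap, with $r=c/d(t)$. After decreasing $\tau$ the energy is bounded on $(t_0,t_0+\tau)$, and we get $\int_M|du(t)|^4\leq Cd(t)^2$ there. Hence $du\in L^4(M\times(t_0,t_0+\tau))$, which implies \eqref{hyp} by H\"older's inequality. \hfill$\square$

\appendix

\section{Parabolic Morrey spaces}\label{app:morrey}

For $U\subset\R^{m+1}$, $1\leq p<\infty$ and $0\leq\lambda\leq m+2$, the space $\Mo^{p,\lambda}(U)$ is defined by the norm
$$\|F\|_{\Mo^{p,\lambda}(U)}^p=\sup_{z,\,r>0}\ r^{-\lambda}\int_{Q_r(z)\cap U}|F|^p .$$
On $M\times\R$ we use geodesic balls. The quantities $o_r$ and $[u]_Q$ of section \ref{sec:pde} are related as follows.

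\begin{lemma}\label{lem:osc}
If $Q_{5r}(z)\subset Q$ and $0<\varrho\leq r$, then
$$o_r(z)\leq C[u]_Q,\qquad\fint_{Q_r(z)}o_\varrho^2\leq C\Big(\frac\varrho r\Big)^{1/2}[u]_Q^2 .$$
\end{lemma}

{\bf Proof:}
For $z'\in Q_r(z)$ we have
$$o_\varrho(z')\leq C\fint_{Q_{2\varrho}(0)}\Big(\fint_{Q_\varrho(z')}|u(\cdot+h)-u|\Big)dh .$$
The definition of $[u]_Q$, with radius $2\varrho$, gives $o_\varrho(z')\leq C[u]_Q$. This contains the first assertion. If instead we first average over $z'\in Q_r(z)$ and use the radius $2r$, we get $\fint_{Q_r(z)}o_\varrho\leq C(\varrho/r)^{1/2}[u]_Q$. The product of these two bounds gives the second assertion. \hfill$\square$

\section{Classical estimates}

For the linear $L^q$ and Schauder theories of the Dirichlet and Neumann problems we refer to \cite{LSU}. If $\p_tu=\dv F_1+F_0$ in $Q_1$, then
\begin{equation}\label{poincare}
\fint_{Q_1}|u-u_{Q_1}|\leq C\int_{Q_1}\big(|\D u|+|F_1|+|F_0|\big).
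\end{equation}
This follows from the Poincar\'e inequality on time slices, since the equation controls the time derivative of a weighted spatial mean of $u$.

Let $a$ satisfy \eqref{ell}. Near $B_{3/4}$ it agrees with a matrix that satisfies similar bounds on all of $\R^m$. Let $\Gamma_a$ be the corresponding fundamental solution of $\p_t-\dv(a\D)$. Aronson's bound \cite{Ar} and interior gradient estimates give $|\D_x\Gamma_a(z,z')|\leq C|z-z'|^{-m-1}$ for $|z-z'|\leq2$. Suppose that $w$ has compact support in $Q_{3/4}$, that $w,\D w\in L^2$, and that $F=\p_tw-\dv(a\D w)\in L^1$. Testing with solutions of the backward equation shows that $w=\int\Gamma_a(\cdot,z')F(z')\,dz'$. Hence
\begin{equation}\label{kernel}
|\D w(z)|\leq C\int\frac{|F(z')|}{|z-z'|^{m+1}}\,dz'\qquad\text{for almost every }z\in Q_{3/4}.
\end{equation}

The Neumann heat kernel of a smooth compact Riemannian manifold satisfies
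\begin{equation}\label{gauss}
0\leq G(x,y,t)\leq Ct^{-m/2}e^{-\operatorname{dist}(x,y)^2/(Ct)}\quad(0<t\leq1),\qquad\int_MG(x,y,t)\,dy=1 .
\end{equation}

Finally, the proof of Theorem \ref{thm:2d}(b) uses the following elliptic result.

\begin{thm}[\cite{ST}, see also \cite{SZ}]\label{thm:ell}
Let $1<p<2$. There exist $\eps,C>0$, depending on $n$ and $p$, such that the following holds. If $v\in W^{1,2}(B_1,\R^n)$ solves $-\Delta v=\Om\cdot\D v+f$ in the unit disc, with $\Om$ anti-symmetric, $\|\Om\|_{L^2}\leq\eps$ and $f\in L^p$, then
$$\|v\|_{W^{2,p}(B_{1/2})}\leq C\big(\|v\|_{L^1(B_1)}+\|f\|_{L^p(B_1)}\big).$$
\end{thm}

\end{document}
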